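# The minimax rate for Gaussian mixtures with unknown, unequal covariances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax rate for estimating the parameters of a mixture of $k$ Gaussians in $\mathbb R^d$ in which every component has its own unknown covariance. For fixed $k\ge2$ and bounded parameters, with no separation and no lower bound on the weights, the Wasserstein risk from $n$ samples is of order
$$\min\{1,\ (d/n)^{1/(4k)}+n^{-1/(8k-4)}\}.$$
Covariances are compared in operator norm, and there are no logarithmic factors. For $k\ge3$ the rate was open even when $d=1$. We also determine the local minimax rate for over-fitted mixtures and the optimal error under contamination. One lemma uses Liu and Moitra's method of annihilating components of a generating function.

## 1. Introduction

Fix $R\ge2$. Let $Z_d$ be the space of pairs $\theta=(\mu,A)$, where $\mu\in\mathbb R^d$ and $A$ is a symmetric $d\times d$ matrix. With $\|A\|$ the operator norm, put
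$$\|\theta\|=|\mu|+\|A\|,\qquad \rho(\theta)=|\mu|+\|A\|^{1/2}.$$
Both define translation-invariant metrics, and $\|\theta\|\lesssim\rho(\theta)$ on bounded sets. Let $\mathcal G_{k,d}$ be the set of probability measures with at most $k$ atoms in
$$\Theta_d=\{(\mu,\Sigma):|\mu|\le R,\ R^{-1}I\preceq\Sigma\preceq RI\}.$$
Write $P_\Gamma=\int N(\mu,\Sigma)\,d\Gamma$. The problem is to estimate $\Gamma\in\mathcal G_{k,d}$ from $n$ samples of $P_\Gamma$. The loss is the Wasserstein distance $W_1$ for the norm $\|\cdot\|$.

### Previous results

*Known covariance.* For $d=1$, Heinrich and Kahn [HK] proved that the rate is $n^{-1/(4k-2)}$, and $n^{-1/(4(k-k_0)+2)}$ near a mixture with $k_0$ components. Doss, Wu, Yang and Zhou [DWYZ] obtained $(d/n)^{1/4}+n^{-1/(4k-2)}$ in dimension $d$.

*Unknown common covariance.* The rate is $n^{-1/(4k)}$ for $d=1$ (Wu and Yang [WY]) and $(d/n)^{1/(4k)}$ in general (Bui [B]).

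*Unequal covariances.* This is Pearson's original model.

- Polynomial rates with non-sharp exponents are due to Kalai, Moitra and Valiant [KMV, MV] and Belkin and Sinha [BS].
- For $d=1$, the first $4k-2$ moments identify the mixture [MV]. Mixtures with all means zero show that this many are needed [WY, §7].
- Hardt and Price [HP] found the rate $n^{-1/12}$ for $k=2$ with weights bounded below; see also [MH]. For general $k$ they proved the lower bound $n^{-1/(6k-2)}$ and asked whether their tight analysis extends.
- Ho and Nguyen [HN] and Zhang and Zhang [ZZ] obtained the rate $(\log n/n)^{1/(4(k-k_0+1))}$ at a *fixed* truth with $k_0$ components. This rate is not uniform, and for $k-k_0\ge3$ it needs a floor on the fitted weights.

The minimax rate is listed as open in [WY, §7], [NW, §3.4] and [ZZ, §5].

### New results

Call $\Gamma$ *$(k_0,\gamma)$-separated* if it has $k_0$ atoms of weight at least $\gamma$ at mutual $\|\cdot\|$-distance at least $\gamma$. Nothing is assumed about its other atoms. Every $\Gamma\in\mathcal G_{k,d}$ is $(1,1/k)$-separated, so $k_0=1$ is the unrestricted problem.

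**Theorem 1.** *Let $1\le k_0<k$, $m=k-k_0+1$ and $0<\gamma\le k^{-2}$. For all $n,d\ge1$ and $\eta\in[0,1]$,*
$$\inf_{\hat\Gamma}\ \sup_{\Gamma,P}\ \mathbb E_{P^{\otimes n}}W_1(\hat\Gamma,\Gamma)\asymp\min\Big\{1,\ (d/n)^{\frac1{4m}}+n^{-\frac1{8m-4}}+\eta^{\frac1{4m-2}}\Big\}.$$
*The supremum is over $(k_0,\gamma)$-separated $\Gamma\in\mathcal G_{k,d}$ and laws $P$ with $\mathrm{TV}(P,P_\Gamma)\le\eta$. The constants depend only on $k,R,\gamma$. The upper bound is attained by an estimator with values in $\mathcal G_{k,d}$ that does not use $k_0$, $\gamma$ or $\eta$.*

The rate in the abstract is the case $k_0=1$, $\eta=0$. Let $\kappa(P,P')=\sup_H|P(H)-P'(H)|$, the supremum being over halfspaces. Note that $\kappa\le\mathrm{TV}$.

**Theorem 2.** *Let $\Gamma\in\mathcal G_{k,d}$ be $(k_0,\gamma)$-separated, let $\Gamma'\in\mathcal G_{k',d}$ with $k'\ge k_0$, and put $p=2(k+k'-2k_0+1)$. Some coupling $\pi$ of $\Gamma$ and $\Gamma'$ satisfies*
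$$\int\rho(\theta-\theta')^p\,d\pi\le C(k,k',R,\gamma)\,\kappa(P_\Gamma,P_{\Gamma'}).$$

For $k'=k$ the exponent is $4m-2$. For $k=k_0$ we recover the inverse inequality of [HN, ZZ] on $\Theta_d$, now without the weight floor.

**Theorem 3.** *For every $m\ge2$ there are two mixtures of $m$ univariate Gaussians with the same first $4m-3$ moments, whose sets of component means differ and whose sets of component variances differ.*

The new point is that the *means* differ. The zero-mean examples give only the lower bound $n^{-1/(4m-2)}$ in $W_1$.

**Corollary 4.**

(a) *Fix $d$ and a mixing measure $\Gamma_0$ with exactly $k_0<k$ atoms, all interior to $\Theta_d$. On every sufficiently small fixed $W_1$-ball about $\Gamma_0$ in $\mathcal G_{k,d}$, the minimax rate is $n^{-1/(8(k-k_0)+4)}$. For the marginal law of the covariances it is $n^{-1/(4(k-k_0)+2)}$.*

(b) *Fix $k\ge2$ and a sufficiently small $\omega>0$. Consider all univariate mixtures of at most $k$ Gaussians with weights at least $\omega$, and let $\sigma^2$ be the variance of the mixture. We want an estimate such that each component of either mixture has a counterpart in the other with mean within $\varepsilon\sigma$ and variance within $\varepsilon^2\sigma^2$. For small $\varepsilon$ and failure probability $\delta\le1/8$, the sample complexity is $\Theta(\varepsilon^{-(8k-4)}\log(1/\delta))$. The lower bound holds for the means alone.*

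Our constants come from compactness and are not explicit. We make no claim about running time.

### Method

Liu and Moitra [LM], working on robust polynomial-time learning, encode a mixture as a generating function $\sum_iw_ie^{q_i(y)}$ with $q_i$ quadratic. They remove components with the operators $\partial_y-q_i'(y)$. By annihilating one mixture and examining what is left of a nearby one, they show that the parameters of the second lie close to the span of those of the first. Their exponents are exponentially small in $k$.

We use the same encoding, and their operators give the linear independence in Lemma 5. In §§2–3 this and a compactness argument show that colliding clusters of components cannot cancel each other, and a count of sign changes gives the exact exponent. In §4 we prove a span bound of the same type as theirs by restricting to a curve on which every $q_i$ is constant. This reduces the problem to bounded dimension with the optimal loss.

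Throughout, implied constants never depend on $d$, $n$ or $\eta$.

## 2. The order of vanishing

For $\theta=(\mu,A)$ let $q_\theta(y)=\mu\cdot y+\frac12y^\top Ay$. When $d=1$ we write $\theta=(a,b)$.

**Lemma 5.** *Let $\theta_1,\dots,\theta_L\in Z_1$ be distinct, and let $Q_1,\dots,Q_L$ be nonzero real polynomials. Then $F=\sum_lQ_le^{q_{\theta_l}}$ is not identically zero, and its order of vanishing at $0$ is at most $\sum_l(\deg Q_l+2)-2$.*

*Proof.* Write $q_l=q_{\theta_l}$ and $\mathcal D_l=\partial_y-q_l'$. Then
$$\mathcal D_l(Qe^{q_i})=\big(Q'+(q_i-q_l)'Q\big)e^{q_i}.$$
If $i=l$, the degree of $Q$ drops. If $i\ne l$, a nonzero $Q$ stays nonzero. Applying high powers of $\mathcal D_2,\dots,\mathcal D_L$ in turn therefore leaves a nonzero polynomial times $e^{q_1}$. Hence $F\not\equiv0$.

For the order, we extend the heat-flow argument of [KMV] to polynomial coefficients. Let $\phi_v$ be the $N(0,v)$ density. We use two standard facts about the property of having at most $s$ sign changes. It passes to pointwise limits. For bounded piecewise continuous functions, it is preserved by convolution with $\phi_v$ [K, Ch. 5].

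Multiplying $F$ by $e^{cy^2}$, we may assume that every $b_l>0$. For $t>-b_l$ put
$$g_l^t(x)=Q_l(-\partial_x)\phi_{b_l+t}(x-a_l),\qquad s_l=\sum_{i\le l}(\deg Q_i+2)-2.$$
The function $f=\sum_lg_l^0$ satisfies $\int e^{xy}f(x)\,dx=F(y)$. We claim that $f$ has at most $s_L$ sign changes. By taking limits, it suffices to treat $b_1>\dots>b_L$.

We show by induction that $f_l^t=g_1^t+\dots+g_l^t$ has at most $s_l$ sign changes for all $t>-b_l$. For $l=1$ it is a Gaussian times a polynomial of degree $s_1$.

Let $l>1$, $p=\deg Q_l$ and $I_h=[a_l-h,a_l+h]$. Let $\psi_h$ vanish off $I_h$ and equal, on $I_h$, the polynomial of degree at most $p$ determined by
$$\int(x-a_l)^j\psi_h(x)\,dx=Q_l^{(j)}(0),\qquad 0\le j\le p.$$
Rescaling to $[-1,1]$ gives $\|\psi_h\|_{L^1}=O(h^{-p})$. By Taylor's theorem, $\psi_h*\phi_{b_l+t}\to g_l^t$ pointwise as $h\to0$. The function
$$f_{l-1}^{-b_l}\,\mathbf 1_{\mathbb R\setminus I_h}+\psi_h$$
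has at most $s_{l-1}+p+2=s_l$ sign changes. Its convolution with $\phi_{b_l+t}$ tends to $f_l^t$. This proves the claim.

Since $f$ is analytic and nonzero, some polynomial $Q$ of degree at most $s_L$ has $Qf\ge0$ and $\int Qf>0$. Hence $F^{(j)}(0)=\int x^jf\ne0$ for some $j\le s_L$. ∎

## 3. Stability and the proof of Theorem 2

An *$N$-measure of radius $B$* is a signed measure $\nu$ on $Z_d$ with at most $N$ atoms, each satisfying $\rho(\theta)\le B$. Its generating function is
$$F_\nu(y)=\int e^{q_\theta(y)}\,d\nu=\sum_{j\ge0}h_j^\nu(y),$$
where $h_j^\nu$ is homogeneous of degree $j$. With $y$ ranging over real unit vectors and $\zeta$ over the closed complex unit disc, put
$$|\nu|_s=\max_{j\le s}\sup_y|h_j^\nu(y)|,\qquad\Delta(\nu)=\sup_{y,\zeta}|F_\nu(\zeta y)|.$$
Cauchy's estimate gives $|\nu|_s\le\Delta(\nu)$. In this section distances refer to $\rho$ unless stated otherwise. We use three elementary facts.

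- Translating the atoms by a bounded $\theta$ multiplies $F_\nu$ by $e^{q_\theta}$. This changes $|\nu|_s$ and $\Delta(\nu)$ by bounded factors.
- The dilation $D_r(\mu,A)=(r\mu,r^2A)$ multiplies distances by $r$, and $F_{D_r\nu}(y)=F_\nu(ry)$.
- A set of at most $N$ points with diameter $r>0$ splits into two nonempty parts at distance at least $r/N$.

**Lemma 6.** *Let $d=1$ and let $\nu$ be an $N$-measure of radius $B$.*

(a) $\Delta(\nu)\le C(N,B)\,|\nu|_{2N-2}$.

(b) *If $\nu=\nu'+\nu''$, where both parts are nonzero and their supports are at distance at least $g>0$, then $\Delta(\nu')+\Delta(\nu'')\le C(N,B,g)\,|\nu|_{2N-2}$.*

*Proof.* We first record a consequence of Cauchy's estimate. Suppose $\Delta(\tilde\nu)\le C|\tilde\nu|_s$ and $\nu=D_r\tilde\nu$ with $0<r\le1/2$. Then on the unit disc
$$\Big|F_\nu-\sum_{j\le s}h_j^\nu\Big|\le2r^{s+1}\Delta(\tilde\nu)\le2Cr\,|\nu|_s.\tag{1}$$

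We induct on $N$. The case of one atom is trivial. Assume (a) for fewer than $N$ atoms.

*Proof of (b).* Suppose a sequence satisfies $\Delta(\nu_i')+\Delta(\nu_i'')>i\,|\nu_i|_{2N-2}$. Pass to a subsequence along which the number of atoms is constant and their positions converge. Let $\theta_1,\dots,\theta_L$ be the distinct limits. Let $\nu_{i,l}$ consist of the $N_l$ atoms tending to $\theta_l$, translated by $-\theta_l$.

For large $i$, each such cluster lies wholly in $\nu_i'$ or wholly in $\nu_i''$. Hence $L\ge2$ and $N_l<N$. By induction,
$$\Delta(\nu_i')+\Delta(\nu_i'')\lesssim M_i:=\max_l|\nu_{i,l}|_{2N_l-2}.$$
So $M_i>0$, and we rescale the weights to make $M_i=1$. Then $|\nu_i|_{2N-2}\to0$.

The radii of the $\nu_{i,l}$ tend to zero. By induction and (1), along a further subsequence each $F_{\nu_{i,l}}$ converges uniformly on the disc to a real polynomial $Q_l$ of degree at most $2N_l-2$. Since $M_i=1$, not all $Q_l$ vanish.

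Thus $F_{\nu_i}\to\sum_lQ_le^{q_{\theta_l}}$, and the Taylor coefficients of the limit vanish through order $2N-2$. But Lemma 5, applied to the nonzero terms, bounds the order of vanishing by $\sum_l2N_l-2\le2N-2$. This is a contradiction.

*Proof of (a).* Let $r>0$ be the diameter of the support. If $r>1/2$, split the support and apply (b) with $g=1/(2N)$. Otherwise translate one atom to $0$ and dilate by $1/r$. The resulting measure has radius and diameter $1$, so it satisfies (a) by the first case. Now apply (1) and translate back. ∎

**Lemma 7.** *Let $d=1$ and let $\nu$ be an $N$-measure of radius $B$. With constants depending on $N,B$:*

(a) $\Delta(\nu)\lesssim\sup_{t\in[-1,1]}|F_\nu(t)|$.

(b) *If every atom has $b>0$, then $\Delta(\nu)\lesssim\sup_x|P_\nu((-\infty,x])|$.*

*Proof.* Otherwise there are $\nu_j$ with $\Delta(\nu_j)=1$ for which the right side tends to zero. By Montel's theorem, a subsequence of $F_{\nu_j}$ converges locally uniformly on the open disc to some $F$. By Lemma 6(a), $F\not\equiv0$.

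In case (a), $F$ vanishes on $(-1,1)$, which is impossible. In case (b), integration by parts gives $P_{\nu_j}\to0$ as tempered distributions. The same holds for the Fourier transforms $\xi\mapsto F_{\nu_j}(i\xi)$. So $F$ vanishes on $i(-1,1)$, which is again impossible. ∎

To pass to higher dimension we use a variant of the slicing arguments in [DWYZ, B].

**Lemma 8.** *For any $M$ real homogeneous polynomials $f_i$ of degree at most $s$ on $\mathbb R^d$, some unit vector $y$ satisfies $|f_i(y)|\ge c\sup_{|z|=1}|f_i(z)|$ for all $i$, where $c=c(M,s)>0$.*

*Proof.* Discard zero polynomials and normalize each supremum to $1$. Restrict to the span of one maximizer of each $f_i$; this reduces to $d\le M$. The normalized tuples then form a compact set on which the product $\prod_if_i$ is never the zero polynomial. So $|\prod_if_i(y)|\ge c$ for some unit $y$. Each factor is at most $1$ in absolute value, hence at least $c$. ∎

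Define $T_p(\nu)$ as the minimum of $\int\rho(\theta-\theta')^p\,d\pi$ over measures $\pi\ge0$ whose marginals are dominated by $\nu^+$ and $\nu^-$ and whose mass is the smaller of the masses of $\nu^\pm$. For probability measures $\Gamma,\Gamma'$, leaving the common mass in place gives a coupling of cost $T_p(\Gamma-\Gamma')$.

Suppose $\nu=\sum_l\nu_l$ with disjoint supports, and the support of $\nu$ has diameter $r$. Matching within each $\nu_l$ leaves mass $|F_{\nu_l}(0)|\le\Delta(\nu_l)$ unmatched. Therefore
$$T_p(\nu)\le\sum_l\big(T_p(\nu_l)+r^p\Delta(\nu_l)\big).\tag{2}$$

**Proposition 9.** *Let $\nu$ be an $N$-measure of radius $B$ in any dimension. The following hold with constants depending only on $N$, $B$ and the parameters $K,g,p$.*

(a) *$\Delta(\nu)\lesssim|\nu|_{2N-2}$, and $\sup_{|y|\le K}|F_\nu(y)|\lesssim\Delta(\nu)$.*

(b) *If $\nu=\nu'+\nu''$ with supports at distance at least $g>0$, then $\Delta(\nu')\lesssim\Delta(\nu)$.*

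(c) *If $\nu=\Gamma-\Gamma'$ and all covariances are positive definite, then $\Delta(\nu)\lesssim\kappa(P_\Gamma,P_{\Gamma'})$.*

(d) *If $p\ge2N-2$, then $T_p(\nu)\lesssim\Delta(\nu)$.*

*Proof.* Let $s=2N-2$. For a unit vector $y$, let $\nu^y$ be the image of $\nu$ under $(\mu,A)\mapsto(\mu\cdot y,y^\top Ay)$. Then $F_{\nu^y}(\zeta)=F_\nu(\zeta y)$. Lemmas 6(a) and 7(b), applied to each $\nu^y$, give the first part of (a) and give (c). The second part of (a) follows from the first, applied to $D_K\nu$.

For (b), apply Lemma 8 to the polynomials $h_j^{\nu'}$ for $j\le s$, together with $(\mu-\mu')\cdot y$ and $y^\top(A-A')y$ for all pairs of atoms. For the resulting $y$, the projected supports are at distance $\gtrsim g$. By Lemma 6(b),
$$\Delta(\nu')\lesssim|\nu'|_s\lesssim|(\nu')^y|_s\lesssim|\nu^y|_s\le\Delta(\nu).$$

For (d) we induct on $N$, following the coarse-graining idea of [HK]. With one atom, $T_p=0$. Otherwise let $r\in(0,2B]$ be the diameter of the support. Translate an atom to $0$ and dilate by $1/r$ to obtain $\tilde\nu$. By (a),
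$$\Delta(\tilde\nu)\lesssim|\tilde\nu|_s\lesssim\max(1,r^{-s})\,\Delta(\nu)\lesssim r^{-p}\Delta(\nu).$$
Split $\tilde\nu$ into two parts at distance at least $1/N$. By (2), induction and (b), $T_p(\tilde\nu)\lesssim\Delta(\tilde\nu)$. Finally, $T_p(\nu)=r^pT_p(\tilde\nu)$. ∎

**Lemma 10.** *In the setting of Theorem 2, suppose $\kappa=\kappa(P_\Gamma,P_{\Gamma'})$ is at most a small constant $\kappa_0(k,k',R,\gamma)$. Then the union of the supports has a partition in which every part $S$ contains at most $k-k_0+1$ atoms of $\Gamma$, contains at most $k'-k_0+1$ atoms of $\Gamma'$, and satisfies $\Delta((\Gamma-\Gamma')|_S)\lesssim\kappa$.*

*Proof.* By Proposition 9(c,d), $T_{2(k+k')-2}(\Gamma-\Gamma')\lesssim\kappa$. So if $\kappa_0$ is small, each of the $k_0$ distinguished atoms of $\Gamma$ has an atom of $\Gamma'$ within $\|\cdot\|$-distance $\gamma/4$.

Join two support points if their $\|\cdot\|$-distance is less than $\gamma/(2(k+k'))$, and take connected components. Each has $\|\cdot\|$-diameter less than $\gamma/2$. So it contains at most one distinguished atom and at most one of the $k_0$ neighbours just found. This gives the counts. Distinct components are at $\rho$-distance $\gtrsim1$, so Proposition 9(b,c) gives the bound. ∎

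*Proof of Theorem 2.* If $\kappa>\kappa_0$, any coupling works. Otherwise each part in Lemma 10 has at most $N=k+k'-2k_0+2$ points, and $p=2N-2$. Apply Proposition 9(d) to each part, then (2). ∎

## 4. Annihilating all components at once

Theorem 2 alone would give the rate $(d/n)^{1/(8m-4)}$. The next result gives the correct dependence on $d$. From here on, $\operatorname{dist}$ refers to $\|\cdot\|$.

**Proposition 11.** *Every $\Gamma'\in\mathcal G_{k,d}$ determines a linear subspace $V\subseteq Z_d$ of dimension at most $C(k)$ with the following property. For all $k_0,\gamma$ and every $(k_0,\gamma)$-separated $\Gamma\in\mathcal G_{k,d}$, with $m=k-k_0+1$,*
$$\int\operatorname{dist}(\theta,V)^{2m}\,d\Gamma\le C(k,R,\gamma)\,\kappa(P_\Gamma,P_{\Gamma'}).$$

We use the following *norming fact*. Suppose a seminorm on a $D$-dimensional space is the maximum of $|\lambda(x)|$ over a compact family of linear functionals. Then it is at most twice the maximum over some $5^D$ of them. To see this, factor out the null space, take a $1/2$-net of the unit sphere, and choose a maximizing functional at each net point.

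*Proof.* **Step 1: the subspace.** Let $\mathcal A$ be the span of the covariances of $\Gamma'$. Put $J=4k(1+2\cdot25^k+k)$. Let $s_{J+1}(A)$ be the $(J+1)$st largest singular value of $A$, or zero if $J\ge d$. We construct a subspace $U\subseteq\mathbb R^d$ of dimension at most $kJ+k$, containing the means of $\Gamma'$, such that the orthogonal projection $\Pi$ onto $U^\perp$ satisfies
$$\|A\Pi\|\le k\,s_{J+1}(A)\qquad(A\in\mathcal A).\tag{3}$$

For $T\ge1$, the set $K_T=\{A\in\mathcal A:s_{J+1}(A)\le1,\ \|A\|\le T\}$ is compact and spans $\mathcal A$. Choose a basis of $\mathcal A$ in $K_T$ of maximal volume. By Cramer's rule, every element of $K_T$ has coordinates in $[-1,1]$ in this basis.

For each basis element take $\min(J,d)$ orthonormal eigenvectors whose eigenvalues are largest in absolute value. Let $\Pi_T$ project onto the orthogonal complement of all these vectors. Then $\|A\Pi_T\|\le k$ for $A\in K_T$. A subsequential limit of $\Pi_T$ as $T\to\infty$ has corank at most $kJ$, and by homogeneity it satisfies (3). Adding the means to its kernel preserves (3).

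Let $\mathrm{Sym}(U)$ be the symmetric matrices with range in $U$, and set
$$V=U\times(\mathcal A+\mathrm{Sym}(U)).$$
This depends only on $\Gamma'$. Now fix $\Gamma$ and let $\kappa=\kappa(P_\Gamma,P_{\Gamma'})$. We may assume $\kappa\le\kappa_0$, since $\Theta_d$ is bounded.

**Step 2: test pairs.** For $\theta=(\mu,M)$ define the seminorm
$$[\theta]=\max\{|\mu\cdot v+u^\top Mv|:\ |u|,|v|\le1,\ v\perp U\}.$$
It dominates both $|\Pi\mu|$ and $\|M\Pi\|$. Also $\|M-(I-\Pi)M(I-\Pi)\|\le2\|M\Pi\|$. Hence $\operatorname{dist}(\theta,V)\le3[\theta]$.

Apply the norming fact on the span of $\{0\}\times\mathcal A$ and the atoms of $\Gamma$, which has dimension at most $2k$. We obtain at most $25^k$ *test pairs* $(u,v)$ such that, for every atom $\theta=(\mu,M)$ of $\Gamma$ and every $A\in\mathcal A$,
$$\operatorname{dist}(\theta,V)\le6\max_{(u,v)}|\mu\cdot v+u^\top(M-A)v|.\tag{4}$$

**Step 3: compensating directions.** Let $\mathcal M$ be the set of covariances of $\Gamma$ and $\Gamma'$. Let $Y_0$ be the space of vectors orthogonal to all means of both measures, and to $Mu$ and $Mv$ for all $M\in\mathcal M$ and all test pairs.

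Call a tuple $(z_1,\dots,z_r)$ in the unit ball of $Y_0$ *admissible* if $z_i^\top Mz_l=0$ for all $i\ne l$ and $M\in\mathcal M$. Let $\tau_z$ be the functional $A\mapsto z^\top Az$ on $\mathcal A$. Take the largest $r$ for which some admissible tuple has $\tau_{z_1},\dots,\tau_{z_r}$ linearly independent; thus $0\le r\le k$. Among admissible $r$-tuples, choose one that maximizes the volume spanned by these functionals, for any fixed inner product on $\mathcal A^*$.

Let $Y$ consist of the vectors in $Y_0$ orthogonal to every $Mz_l$ with $M\in\mathcal M$. Its codimension in $\mathbb R^d$ is at most $J/2$. Take $z\in Y$ with $|z|\le1$. Appending $z$ keeps the tuple admissible, so $\tau_z$ is a linear combination of the $\tau_{z_l}$. Replacing any $z_l$ by $z$ also keeps it admissible, so the coefficients lie in $[-1,1]$.

A symmetric matrix differs from its compression to $Y$ by a matrix of rank at most $J$. With (3), this gives
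$$\|A\Pi\|\le k\sup_{z\in Y,\,|z|\le1}|z^\top Az|\le k\sum_l|\tau_{z_l}(A)|\qquad(A\in\mathcal A).$$
Choose $A_1,\dots,A_r\in\mathcal A$ with $\tau_{z_i}(A_l)=\mathbf 1_{i=l}$. For any symmetric $M$ put $\hat M=\sum_l(z_l^\top Mz_l)A_l\in\mathcal A$. The last display implies
$$\|A_l\Pi\|\le k,\qquad(A-\hat A)\Pi=0\quad(A\in\mathcal A).\tag{5}$$

**Step 4: the curve.** Fix a test pair $(u,v)$. For $|t|\le1$ set
$$\beta_l(t)=2t\,u^\top A_lv+t^2\,v^\top A_lv,\qquad y(t)=u+tv+\sum_l\sqrt{4k-\beta_l(t)}\;z_l.$$
By (5), $|\beta_l|\le3k$. So $y(t)$ is real and $|y(t)|\le C(k)$.

Let $\theta=(\mu,M)$ be an atom of either measure. By the orthogonality conditions, all cross terms involving a $z_l$ vanish, and
$$q_\theta(y(t))=q_\theta(u+tv)+\tfrac12\sum_l\big(4k-\beta_l(t)\big)z_l^\top Mz_l=q_\theta(y(0))+a_\theta t+\tfrac12b_\theta t^2,$$
where
$$a_\theta=\mu\cdot v+u^\top(M-\hat M)v,\qquad b_\theta=v^\top(M-\hat M)v.$$
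By (5), $|a_\theta|$ and $|b_\theta|$ are at most $C(k,R)$. For every atom of $\Gamma'$ both vanish, by (5) and because $\mu\in U$. So differentiation along the curve annihilates every component of $\Gamma'$.

**Step 5: what remains of $\Gamma$.** Take a part $S$ from Lemma 10 and put $\nu=(\Gamma-\Gamma')|_S$. Then
$$F_\nu(y(t))-F_\nu(y(0))=\sum_{\theta\in S}\Gamma(\{\theta\})\,e^{q_\theta(y(0))}\big(e^{a_\theta t+b_\theta t^2/2}-1\big).$$
By Proposition 9(a), the left side is $O(\kappa)$ on $[-1,1]$. The right side is the generating function of an $(m+1)$-measure on $Z_1$ of bounded radius. This measure has total mass zero, and its negative part sits at the origin. Lemma 7(a) and Proposition 9(d), with $p=2m$, give
$$\sum_{\theta\in S}\Gamma(\{\theta\})\,e^{q_\theta(y(0))}\,|a_\theta|^{2m}\lesssim\kappa.$$
The exponential factors are bounded below. Sum over the parts and the test pairs, and apply (4) with $A=\hat M$. ∎

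## 5. The upper bound in Theorem 1

We use the classical minimum distance estimator. In dimension $e$, fix a finite subset of $\mathcal G_{k,e}$ whose laws form a $1/n$-net in total variation. Output the member $\tilde\Gamma$ whose law is closest in $\kappa$ to the empirical measure $P_n$. Halfspaces have VC dimension $e+1$, so $\mathbb E\,\kappa(P_n,P)\lesssim\sqrt{e/n}$ for every $P$ [V, §8.3]. If $\mathrm{TV}(P,P_\Gamma)\le\eta$, the triangle inequality gives
$$\mathbb E\,\kappa(P_{\tilde\Gamma},P_\Gamma)\lesssim\sqrt{e/n}+\eta.\tag{6}$$

The loss is bounded, so assume $n\ge2$. As in [DWYZ], we reduce the dimension and then estimate again.

1. Apply the minimum distance estimator to the first half of the sample, obtaining $\Gamma_1$. Let $V$ be its subspace from Proposition 11.

2. We have $\|(\mu,A)\|=\max|\mu\cdot u+v^\top Av|$ over unit vectors $u,v$. Apply the norming fact on $V$, and let $E\subseteq\mathbb R^d$ be the span of the selected vectors. Then $e=\dim E\le C(k)$. Identify $E$ with $\mathbb R^e$, and let $\Psi:Z_d\to Z_e$ be compression to $E$. This map is a contraction, sends $\Theta_d$ into $\Theta_e$, and satisfies $\|\theta\|\le2\|\Psi\theta\|$ on $V$. Consequently
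$$\|\theta\|\le2\|\Psi\theta\|+3\operatorname{dist}(\theta,V)\qquad(\theta\in Z_d).\tag{7}$$

3. Project the second half of the sample onto $E$ and apply the minimum distance estimator there, obtaining $\Gamma_2\in\mathcal G_{k,e}$.

4. Move each atom $\xi$ of $\Gamma_2$ to a minimizer $\lambda(\xi)$ of $\operatorname{dist}(\theta,V)+\|\Psi\theta-\xi\|$ over $\theta\in\Theta_d$. Output the resulting measure $\hat\Gamma$.

The estimator involves finitely many choices, so it is measurable. By (7) and the minimality of $\lambda(\xi)$, every $\theta\in\Theta_d$ satisfies
$$\|\theta-\lambda(\xi)\|\le6\big(\operatorname{dist}(\theta,V)+\|\Psi\theta-\xi\|\big).$$
Put $X=\int\operatorname{dist}(\theta,V)\,d\Gamma$. Then
$$W_1(\Gamma,\hat\Gamma)\le6X+6\,W_1(\Psi\Gamma,\Gamma_2).$$
Proposition 11, (6) and Jensen's inequality give $\mathbb EX\lesssim(\sqrt{d/n}+\eta)^{1/(2m)}$.

If $X>\gamma^2/12$, the loss is $\lesssim X$ because it is bounded. Otherwise each distinguished atom of $\Gamma$ is within $\gamma/12$ of $V$, and (7) shows that $\Psi\Gamma$ is $(k_0,\gamma/4)$-separated. Given the first half of the sample, the projected second half is i.i.d. from a law within $\eta$ of $P_{\Psi\Gamma}$. So Theorem 2 and (6) bound the conditional expectation of $W_1(\Psi\Gamma,\Gamma_2)$ by a constant times $(n^{-1/2}+\eta)^{1/(4m-2)}$.

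Since $\eta^{1/(2m)}\le\eta^{1/(4m-2)}$, the upper bound follows. ∎

## 6. Proof of Theorem 3

We reverse the degeneration in Lemma 6. We shrink a configuration until its generating function is nearly a polynomial, and then add one atom to gain two orders of vanishing.

Let $d=1$ and write $F_\nu=\sum_jc_j(\nu)y^j$. Suppose $\nu$ has exactly $N$ atoms, and put $s=2N-2$. Call $\nu$ *extremal* if

- $c_0=\dots=c_{s-1}=0$, and
- the map from the $3N$ weights and coordinates to $(c_0,\dots,c_s)$ has surjective differential at $\nu$.

By Lemma 5, an extremal measure has $c_s\ne0$. A single atom is extremal.

The Hermite polynomials are defined by $e^{ay-y^2/2}=\sum_jH_j(a)y^j/j!$. Their roots are real, simple and symmetric about $0$, and $H_{s+1}'=(s+1)H_s$.

**Lemma 12.** *Let $\nu$ be extremal with $N$ atoms, and let $a$ be a root of $H_{s+1}$. There is an extremal measure with $N+1$ atoms as follows. Of its atoms, $N$ are arbitrarily close to $(0,0)$ and have weights of the same signs as those of $\nu$. The last is arbitrarily close to $(a,-1)$, and its weight has the sign of $-c_s(\nu)H_s(a)$.*

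*Proof.* Since $H_s(a)\ne0$, we can define $w\ne0$ by $wH_s(a)/s!=c_s(\nu)$. By surjectivity there is a smooth family $\nu_z$ of measures with $N$ atoms, indexed by $z$ near $z^0=(0,\dots,0,c_s(\nu))$, with $\nu_{z^0}=\nu$ and $c_j(\nu_z)=z_j$ for $j\le s$.

Let $p^0=(wH_j(a)/j!)_{j\le s}$. For $(\varepsilon,p,\alpha)$ near $(0,p^0,a)$, the point $z=(\varepsilon^{s-j}p_j)_{j\le s}$ is near $z^0$. For $\varepsilon>0$ put
$$\nu^*=\varepsilon^{-s}D_\varepsilon\nu_z-w\,\delta_{(\alpha,-1)}.$$
Its coefficients are
$$c_j(\nu^*)=p_j-\frac{wH_j(\alpha)}{j!}\quad(j\le s),\qquad c_{s+1}(\nu^*)=\varepsilon\,c_{s+1}(\nu_z)-\frac{wH_{s+1}(\alpha)}{(s+1)!}.$$
The right sides extend smoothly across $\varepsilon=0$ and vanish at $(0,p^0,a)$. There, their Jacobian in $(p,\alpha)$ is triangular with diagonal $1,\dots,1,-c_s(\nu)$.

By the implicit function theorem, for every small $\varepsilon>0$ there is $(p,\alpha)$ at which $c_0(\nu^*)=\dots=c_{s+1}(\nu^*)=0$ and the Jacobian is still invertible. Moreover $(p,\alpha)\to(p^0,a)$ as $\varepsilon\to0$. This $\nu^*$ has $N+1$ distinct atoms with the stated positions and signs.

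By the chain rule, $(c_0,\dots,c_{s+1})$ has surjective differential at $\nu^*$. Scaling all weights moves $(c_0,\dots,c_{s+2})$ in the direction $(0,\dots,0,c_{s+2})$, and $c_{s+2}\ne0$ by Lemma 5. Hence $\nu^*$ is extremal. ∎

Start with one positive atom. The first step, where $s=0$, adds a negative atom. In each later step $s\ge2$, and $H_s$ has opposite signs at the two largest roots of $H_{s+1}$. So we can choose the sign of the new atom. We thus reach an extremal measure with $m$ positive and $m$ negative atoms, for which $c_0=\dots=c_{4m-3}=0$.

In the last step $s=4m-4\ge4$, so the two largest roots are both positive. The last atom therefore differs from all the others in each coordinate.

Add a constant to every $b$ to make them all positive. This preserves the order of vanishing. The positive and negative parts have equal mass because $c_0=0$. Normalize them to probability measures $\Lambda,\Lambda'$. Since $F_\Lambda$ and $F_{\Lambda'}$ are the moment generating functions of $P_\Lambda$ and $P_{\Lambda'}$, the first $4m-3$ moments agree. ∎

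## 7. Lower bounds and Corollary 4

We use the inequalities of Le Cam, Fano, Pinsker and Bretagnolle–Huber in their standard forms [T, Ch. 2].

**Embedding.** Let $\Gamma_0$ have $k_0$ atoms, including an interior atom $\theta_0=(\mu_0,\Sigma_0)$ of weight $w_0$. Let $\Lambda$ be a probability measure on $Z_1$ with at most $m$ atoms, let $v$ be a unit vector, and put $x=\Sigma_0^{1/2}v$. Define $\Gamma(\Lambda,v,t)$ by spreading the mass $w_0$ over the points
$$\theta_0+(ta\,x,\ t^2b\,xx^\top),\qquad(a,b)\sim\Lambda.$$
For small $t$ this measure lies in $\mathcal G_{k,d}$. Put $P_{\Lambda,t}=\int N(ta,1+t^2b)\,d\Lambda$. Convexity and affine invariance of KL divergence give
$$\mathrm{KL}\big(P_{\Gamma(\Lambda',v,t)}\,\|\,P_{\Gamma(\Lambda,v,t)}\big)\le\mathrm{KL}(P_{\Lambda',t}\|P_{\Lambda,t})\le\chi^2(P_{\Lambda',t}\|P_{\Lambda,t}).\tag{8}$$
By Kantorovich duality, $W_1$ depends only on the difference of the two measures. So the unchanged atoms can be ignored when computing it.

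For Theorem 1, take $\Gamma_0$ uniform on $(je_1/k,I)$ for $0\le j<k_0$, and take $\theta_0=(0,I)$. One of the new atoms has weight at least $1/(k_0m)\ge k^{-2}$. So for $t$ below a constant independent of $d$, the perturbed measures are $(k_0,\gamma)$-separated.

**The second and third terms.** Take $\Lambda,\Lambda'$ from §6, translated so that $U\sim P_\Lambda$ and $U'\sim P_{\Lambda'}$ have mean zero. We use the usual moment-matching bound [HP, WY]. The law $P_{\Lambda,t}$ is that of $tU$ plus an independent standard Gaussian. Its density relative to $N(0,1)$ is
$$\mathbb E\,e^{tUx-t^2U^2/2}=\sum_j\frac{t^j\,\mathbb EU^j}{j!}H_j(x).$$
By Jensen's inequality this is at least $e^{-t^2\mathbb EU^2/2}$. The absolute moments of $U$ and $U'$ are at most $C^j\sqrt{j!}$, so for small $t$ the series converges in $L^2(\phi_1)$, and
$$\chi^2(P_{\Lambda',t}\|P_{\Lambda,t})\lesssim\sum_{j\ge4m-2}\frac{t^{2j}(\mathbb EU^j-\mathbb EU'^j)^2}{j!}\lesssim t^{8m-4}.\tag{9}$$

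The sets of means differ, so the two embedded measures are at $W_1$-distance $\gtrsim t$. Le Cam's method with $t=cn^{-1/(8m-4)}$ gives the second term. For $t=c\eta^{1/(4m-2)}$, Pinsker's inequality puts the two laws within total variation distance $\eta$. One data distribution is then admissible for both parameters, which gives the third term.

**The first term.** Here we use the quadrature construction of [WY, B]. Let $U$ follow the $m$-point Gauss–Hermite law, so that $\mathbb EH_j(U)=0$ for $1\le j<2m$. Let $\Lambda$ be the law of $(U,-1)$. For $t\le1/2$, Mehler's formula gives the convergent series
$$\chi^2(P_{\Lambda,t}\|N(0,1))=\sum_{j\ge2m}\frac{t^{2j}(\mathbb EH_j(U))^2}{j!}\lesssim t^{4m}.$$
By (8), $\mathrm{KL}(P_{\Gamma(\Lambda,v,t)}\|P_{\Gamma_0})\lesssim t^{4m}$ for every $v$.

For $d$ above an absolute constant, there are $e^{cd}$ unit vectors with pairwise inner products at most $1/2$ in absolute value. The corresponding measures are at mutual $W_1$-distance at least $\frac{\sqrt3}2w_0t\,\mathbb E|U|\gtrsim t$. Fano's inequality with $t=c\min\{1,(d/n)^{1/(4m)}\}$ gives the first term. For bounded $d$, that term is dominated by the second. This completes the proof of Theorem 1. ∎

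**Proof of Corollary 4(a).** All members of a small ball about $\Gamma_0$ are $(k_0,\gamma)$-separated for one fixed $\gamma>0$. Apply Theorem 2 and (6). The resulting coupling has expected $\rho^{4m-2}$-cost $O(n^{-1/2})$, and Jensen's inequality gives both upper bounds.

For the lower bounds, embed the pair in (9) at $\Gamma_0$ with $t=cn^{-1/(8m-4)}$. For large $n$ both measures lie in the ball. Their mean marginals are $\gtrsim t$ apart, and their covariance marginals are $\gtrsim t^2$ apart. ∎

**Proof of Corollary 4(b).** Among mixtures of at most $k$ Gaussians with weights at least $\omega$, choose one whose $\kappa$-distance to $P_n$ is within $1/n$ of the infimum. By the Dvoretzky–Kiefer–Wolfowitz inequality, with probability $1-\delta$ its distance to the truth satisfies $\kappa\lesssim\sqrt{\log(1/\delta)/n}$.

Since $\kappa$ is affine invariant, we may assume in the analysis that the truth has mean $0$ and variance $1$. Let $K=4/\sqrt\omega$. If $\kappa\le\omega/16$, Chebyshev's inequality shows that both mixtures put mass at most $\omega/4$ outside $[-K,K]$. Every component then puts mass at least $3/4$ inside, so its mean and variance are bounded in terms of $\omega$.

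Proposition 9(c,d) gives a coupling with $\rho^{4k-2}$-cost $O(\kappa)$. As all weights are at least $\omega$, each component has a counterpart at $\rho$-distance $O(\kappa^{1/(4k-2)})$. This proves the upper bound.

For the lower bound, use the pair in (9) with $m=k$ and $t=C\varepsilon$. Its weights depend only on $k$, so they exceed $\omega$ when $\omega$ is small. For large $C$, no output is accurate for both sets of means. By the Bretagnolle–Huber inequality, one of the two failure probabilities is at least $\frac14\exp(-C'n\varepsilon^{8k-4})$. Hence $n\gtrsim\varepsilon^{-(8k-4)}\log(1/\delta)$. ∎
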